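\documentclass[12pt]{amsart}

\usepackage{amssymb,amsfonts,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Top cohomology of $\mathcal M_g$ with symplectic coefficients]{Configurations on graphs applied to the top cohomology of $\mathcal{M}_g$ with symplectic coefficients}
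\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which tensor powers of the symplectic local system $H$ support cohomology of $\calM_g$ in its virtual cohomological dimension: $H^{4g-5}(\calM_g;H^{\otimes r})$ is nonzero if and only if $r$ is even and $r\ge g$. It follows that the rational cohomology of $\calM_{g,n}$ vanishes in its virtual cohomological dimension for all $n\le g$. This was known for $n\le 2$.

The proof moves points from a surface onto graphs, where they are described by words. Comparing the graphs that come from double and triple covers of the line gives an equation in a quadratic algebra, which has no solutions for $r<g$. Nonzero classes in the complementary range are built from the theta graph.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with mapping class group $\Mod_g$, and let $H=H_1(\Sigma;\Q)\cong H^1(\Sigma;\Q)$. By work of Harer \cite{Harer}, the virtual cohomological dimension of the moduli stack $\calM_g$ is $4g-5$, and that of $\calM_{g,n}$ is $4g-4+n$ for $n\ge1$. The curve complex $\calC=\calC(\Sigma)$ has reduced homology only in degree $2g-2$. The \emph{Steinberg module} $\St=\widetilde H_{2g-2}(\calC;\Q)$ is the rational dualizing module of $\Mod_g$, so that
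\begin{equation}\label{eq:duality}
H^{4g-5}(\calM_g;V)^*\cong \Hom_{\Mod_g}(\St,V^*)
\end{equation}
for every finite dimensional rational representation $V$ of $\Mod_g$.

Church--Farb--Putman \cite{CFP} and Morita--Sakasai--Suzuki \cite{MSS} proved that this top cohomology is zero for $V=\Q$. It is not zero for all $V$. To our knowledge it has been open how far their theorem extends, either to symplectic coefficients or to more than two marked points. For tensor powers of $H$ we give the complete answer.

\begin{thm}\label{thm:main}
Let $g\ge2$ and $r\ge0$. Then $H^{4g-5}(\calM_g;H^{\otimes r})\ne0$ if and only if $r$ is even and $r\ge g$.
\end{thm}

\noindent In terms of the irreducible symplectic local systems $V_\lambda$, the least value of $|\lambda|$ for which $H^{4g-5}(\calM_g;V_\lambda)\neq0$ is therefore exactly $2\lceil g/2\rceil$. For marked points we obtain a vanishing range that is linear in the genus.

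\begin{thm}\label{thm:marked}
Let $g\ge 2$. Then $H^{4g-4+n}(\calM_{g,n};\Q)=0$ for $1\le n\le 2\lceil g/2\rceil$.
\end{thm}

\noindent This concerns the whole cohomology group, in all weights. Unlike Theorem~\ref{thm:main}, it is not claimed to be sharp; see Remark~\ref{rmk:open}.

Bibby--Chan--Gadish--Yun \cite{BCGY} describe points on a graph by a two-step complex of words, and use the homotopy invariance of compactified configuration spaces to pass from one graph to another. We apply this to a rose lying in a surface, in the first of the following four steps.

\subsubsection{Reduction to configurations on a rose graph}
In its lowest degree, the compactly supported cohomology of $\Conf_n(\Sigma)$ embeds in that of a rose in $\Sigma$. The cell structure of \cite{BCGY} then shows that it is built from $H^{\otimes j}$ with $j\le n-1$. Thus Theorem~\ref{thm:marked} follows from Theorem~\ref{thm:main}. See Proposition~\ref{prop:rose}.

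\subsubsection{Reduction to double and triple covers}
A theorem of Broaddus \cite{Broaddus} implies that an equivariant map $\St\to H^{\otimes r}$ is determined by its value $\varphi$ on one sphere. This sphere comes from a double cover of the line with real branch points. Triple covers with real branch points give relations that $\varphi$ must satisfy. See Propositions~\ref{prop:generator} and~\ref{prop:relation}.

\subsubsection{An equation in an algebra of words}
In each cover, the preimage of the real line is a graph. Words in the branch points and in $r$ points on these graphs form an algebra $\calA$, in which all the relations combine into one equation for $\varphi$. We evaluate the equation in a module over $\calA$ and count runs of a certain letter. The count is at most $r$ on one side and reaches $2\lceil g/2\rceil$ on the other. See Lemma~\ref{lem:equation} and Proposition~\ref{prop:vanishing}.

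\subsubsection{Classes from the theta graph}
In genus $2$, the theta graph gives a nonzero map $\St\to\Lambda^2H$. Cutting along separating curves combines such maps into maps in higher genus, at a cost of two tensor factors for every two handles. See Proposition~\ref{prop:nonvanishing}.

\subsection{Related work}

\subsubsection{Cohomology in the virtual cohomological dimension}
The earlier results that we know are as follows.
\begin{itemize}
\item The top rational cohomology of $\calM_{g,n}$ vanishes for $n=0,1$ by \cite{CFP,MSS}, and for $n=2$ by Wong \cite[\S4]{Wong}.
\item It is nonzero for $(g,n)=(2,4)$ and $(3,8)$, by the top weight calculations tabulated in \cite{BCGY,BCGY2}.
\item With level structure it is very large, by Fullarton--Putman \cite{FP} and Brendle--Broaddus--Putman \cite{BBP}.
\item For $\mathrm{SL}_n(\Z)$, Church--Putman \cite{CP} prove that the top cohomology with coefficients in a fixed algebraic representation vanishes once $n$ is large. Theorem~\ref{thm:main} is a sharp analogue for $\Mod_g$.
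\end{itemize}

\subsubsection{Configuration spaces}
Words of points on arcs were used by Moriyama \cite{Moriyama} to study representations of mapping class groups. The polynomial nature of the cohomology of configurations on a rose is studied in \cite{TW,GH}. We regard Proposition~\ref{prop:rose} as essentially known, and include a short proof.

\subsubsection{Branched covers and quadratic algebras}
The idea that covers of low degree govern the high-dimensional topology of $\calM_g$ goes back to Arbarello's flag of Weierstrass loci \cite{Arbarello}; see also \cite{Mondello}. Our words in transpositions label Fox--Neuwirth cells of Hurwitz spaces, as in \cite{ETW}. Up to signs, the three-term relations in $\calA$ are those of Fomin--Kirillov \cite{FK}. Equation \eqref{eq:commutator} has the shape of the equation for Ihara's stable derivations \cite{Ihara}.

\subsubsection{Spheres and brackets}
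Associahedral spheres in curve complexes appear in \cite{Broaddus,BBM}. On such a sphere, the product of \S\ref{sec:theta} is a sum over the diagonals of a polygon, like the cobracket of Goncharov's dihedral Lie coalgebra \cite{Goncharov}.

\section{Compactified configurations on a surface and on a rose}\label{sec:rose}

All homology and cohomology has rational coefficients unless others are shown. For a compact Hausdorff space $X$, let $\Conf_n(X)^+$ be the quotient of $X^n$ by the locus where two coordinates agree. Its reduced cohomology is $H^*_c(\Conf_n(X))$. We use two facts from \cite[Proposition 2.1 and Lemma 2.4]{BCGY}.
\begin{enumerate}
\item $\Conf_n(-)^+$ is functorial for all continuous maps, and takes homotopic maps to homotopic maps.
\item Let $R$ be a rose with vertex $v$. Apart from the base point, $\Conf_n(R)^+$ has cells only in dimensions $n-1$ and $n$. The $(n-1)$-cells consist of the configurations in which $v$ is occupied.
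\end{enumerate}

\begin{prop}\label{prop:rose}
Let $n\ge1$. Then $H^q_c(\Conf_n(\Sigma))=0$ for $q<n-1$. The $\Mod_g$-module $H^{n-1}_c(\Conf_n(\Sigma))$ has a finite filtration whose quotients embed in modules $H^{\otimes j}$ with $j\le n-1$.
\end{prop}

\begin{proof}
Write $\Sigma$ as the union of a rose $R$ with $2g$ petals and an open disc $B$. The complement of $\Conf_n(R)$ in $\Conf_n(\Sigma)$ is stratified by copies of $\Conf_k(B)\times\Conf_{n-k}(R)$ with $k\ge1$. The compactly supported cohomology of the two factors begins in degrees at least $k+1$ and $n-k-1$. So restriction
\[
H^q_c(\Conf_n(\Sigma))\longrightarrow H^q_c(\Conf_n(R))
\]
is injective for $q\le n-1$, and (2) gives the first claim.

Represent a mapping class by a homeomorphism $f$ fixing $v$ and the center of $B$. Composing $f|_R$ with the retraction of the punctured surface onto $R$ gives a based map $f_R\colon R\to R$ homotopic to $f|_R$ in $\Sigma$. By (1), restriction intertwines $f^*$ and $f_R^*$.

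For a simple graph $\Gamma$ on a finite set $I$, let $R_\Gamma$ be the smash power $R^{\wedge I}$ modulo the loci $x_i=x_j$ for edges $ij$ of $\Gamma$. For each edge $e$ there is a cofiber sequence $R_{\Gamma/e}\to R_{\Gamma\setminus e}\to R_\Gamma$, natural in based self-maps of $R$. By induction on the number of edges, $\widetilde H^*(R_\Gamma)$ has a natural finite filtration by subquotients of $H^1(R)^{\otimes j}$ with $j\le|I|$.

By (2), $H^{n-1}_c(\Conf_n(R))$ embeds in the cohomology of the $(n-1)$-skeleton. This skeleton is naturally a wedge of $n$ copies of $R_\Gamma$, with $\Gamma$ the complete graph on $n-1$ vertices. Pull the filtration back to $H^{n-1}_c(\Conf_n(\Sigma))$. Its quotients are subquotients of the $H^{\otimes j}$, and they embed because $H^{\otimes j}$ is semisimple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marked}, assuming Theorem~\ref{thm:main}]
By Poincar\'e duality and Proposition~\ref{prop:rose}, the fiber $\Conf_n(\Sigma)$ of $\calM_{g,n}\to\calM_g$ has no cohomology above degree $n+1$. The Serre spectral sequence and \eqref{eq:duality} give
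\[
H^{4g-4+n}(\calM_{g,n})^*\cong\Hom_{\Mod_g}\bigl(\St,H^{n-1}_c(\Conf_n(\Sigma))\bigr).
\]
By Theorem~\ref{thm:main}, there is no nonzero equivariant map $\St\to H^{\otimes j}$ for $j<2\lceil g/2\rceil$. Now apply Proposition~\ref{prop:rose} and the left exactness of $\Hom$.
\end{proof}

\section{From branched covers to the Steinberg module}\label{sec:covers}

\subsection{Words and their covers}

Let $d\in\{2,3\}$. Give a transposition in $S_d$ \emph{norm} $1$ and a $3$-cycle norm $2$. A \emph{word} is a sequence $w=(\pi_1,\dots,\pi_m)$ of nonidentity elements of $S_d$ whose product is a $d$-cycle and whose norms add up to $2g+d-1$.

A word determines a $d$-sheeted cover $\Sigma_w\to\C\cup\{\infty\}$, branched over $1,\dots,m$ and $\infty$. Its sheets are labelled over the lower half-plane, and its monodromy around $j$ is $\pi_j$. There is one point over $\infty$, and $\Sigma_w$ has genus $g$.

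For $d=2$ there is just one word, which we call $w_0$. It has $2g+1$ letters. A word with $d=3$ is \emph{simple} if its letters are all transpositions, so that $m=2g+2$. A simple word is \emph{special} if it is $(\tau,\dots,\tau,\tau')$ or $(\tau',\tau,\dots,\tau)$ with $\tau\ne\tau'$.

The \emph{gaps} of $w$ are the intervals $[j,j+1]$, indexed by $j\in\{1,\dots,m-1\}$. For a set $S$ of gaps, let $Y_S\subset\Sigma_w$ be the preimage of a regular neighborhood of the union of $\{1,\dots,m\}$ and the gaps in $S$. Let $\mu_S$ be the set of isotopy classes of essential boundary curves of $Y_S$. Call $S$ \emph{small} if $Y_S$ is a union of discs, and \emph{large} if some component of $Y_S$ has first Betti number $2g$. Call a gap $j$ \emph{removable} if $\pi_j$ and $\pi_{j+1}$ are distinct transpositions.

\begin{lem}\label{lem:gaps}
Let $S$ be a nonempty proper set of gaps of $w$.
\begin{enumerate}
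\item $S=\{j\}$ is small if and only if $j$ is removable.
\item $S$ is large if and only if $w$ is special and $S$ consists of all gaps except the removable one.
\item If $S$ is neither small nor large, then $\mu_S$ is nonempty.
\end{enumerate}
\end{lem}

\begin{proof}
A component of $Y_S$ covers a disc containing some consecutive branch points. If it has $e$ sheets and total ramification $N$, its first Betti number is $N-e+1$. This gives (1).

If that number is $2g$, then $e\ge2$ and $N=2g+e-1$. Since $S$ is proper, $N\le 2g+d-2$. Hence $d=3$ and $e=2$, and the disc contains $2g+1$ equal transpositions. This gives (2), the converse being clear.

The preimage of $[1,m]$ is a graph and a deformation retract of $\Sigma_w$ minus a point. As $Y_S$ retracts onto a subgraph, $H_1(Y_S)$ injects into $H_1(\Sigma_w)$. If every boundary curve of a component bounds a disc, then the component lies in a disc or is a complement of discs. By injectivity its first Betti number is $0$ or $2g$. This gives (3).
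\end{proof}

We compare the covers by two kinds of collapse.

If $j$ is removable, let $w/j$ be the word obtained by replacing $\pi_j,\pi_{j+1}$ by their product. The preimage of the gap $j$ is a tree, and collapsing it gives a map $\kappa_j\colon\Sigma_w\to\Sigma_{w/j}$.

If $w$ is special, its $2g+1$ equal letters lie in one of the open half-planes $\operatorname{Re}z<2g+\frac32$ and $\operatorname{Re}z>\frac32$. The preimage of that half-plane has a two-sheeted component $U$. Reparametrizing $\operatorname{Re}z$ by an increasing function, and numbering the two sheets in order, identifies $U$ with $\Sigma_{w_0}$ minus the point over $\infty$. Collapsing the complement of $U$ gives a map $\kappa\colon\Sigma_w\to\Sigma_{w_0}$.

Both maps have degree one, so they are homotopic to orientation-preserving homeomorphisms. We use them to identify curve complexes. Then $\kappa_j$ takes $\mu_{S\cup\{j\}}$ to the multicurve $\mu_S$ of $w/j$, and it respects smallness and largeness. Likewise $\kappa$ takes $\mu_S$ to the multicurve $\mu_S$ of $w_0$, when $S$ omits the removable gap. In both cases the remaining gaps are renumbered in order.

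\subsection{Chains in the curve complex}

Given an ordering $(j_1,\dots,j_{m-1})$ of the gaps of $w$, put $S_i=\{j_1,\dots,j_i\}$. Call the ordering \emph{admissible} if $S_1$ is not small and $S_{m-2}$ is not large. In that case $\mu_{S_1},\dots,\mu_{S_{m-2}}$ are nonempty. They lie in a common simplex of $\calC(\Sigma_w)$, because the subsurfaces are nested. Let $\langle\mu_{S_1},\dots,\mu_{S_{m-2}}\rangle$ be the affine singular simplex spanned by their barycenters, and set
\[
z(w)=\sum_{\text{admissible}}\sgn(j_1,\dots,j_{m-1})\,\langle\mu_{S_1},\dots,\mu_{S_{m-2}}\rangle .
\]
This is an element of degree $m-3$ in the augmented singular chain complex.

\begin{lem}\label{lem:boundary}
Under the identifications above,
\begin{equation}\label{eq:boundary}
\partial z(w)=\sum_{j\text{ removable}}(-1)^j z(w/j)+
\begin{cases} z(w_0)& \text{if $w$ is special,}\\ 0&\text{otherwise.}\end{cases}
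\end{equation}
In particular, $z(w_0)$ is a cycle of degree $2g-2$.
\end{lem}

\begin{proof}
We have $m\ge g+1\ge3$. If $m=3$, then all letters are $3$-cycles, $z(w)$ is a difference of two points, and both sides vanish. So let $m\ge4$.

Deleting the vertex $\mu_{S_i}$ gives the same face for two orderings that differ by exchanging $j_i$ and $j_{i+1}$. These faces cancel unless exactly one of the two orderings is admissible. That can happen only for $i=1$ and $i=m-2$.

For $i=1$, the surviving orderings are the admissible $(k,j,\dots)$ with $j$ removable. Each contributes $-\sgn(j,k,\dots)\langle\mu_{S_2},\dots,\mu_{S_{m-2}}\rangle$. Add the same expression for all orderings $(j,k,\dots)$ in which $j$ and $k$ are both removable, $S_2$ is not small and $S_{m-2}$ is not large. The added terms cancel in pairs. The sum now runs over all removable $j$ and all admissible orderings $(k,\dots)$ for $w/j$. Since $-\sgn(j,k,\dots)=(-1)^j\sgn(k,\dots)$, it equals the first term of \eqref{eq:boundary}.

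For $i=m-2$, Lemma~\ref{lem:gaps} shows that faces survive only if $w$ is special. If $e$ is its removable gap, they come from the orderings $(\dots,e,k)$. As $m-3$ is odd, such a face has sign $-\sgn(\dots,e,k)=\sgn(\dots,k,e)$. This is the sign of the ordering of the other $2g$ gaps, because $e$ is the first or the last gap. So these faces add up to $z(w_0)$.
\end{proof}

\subsection{A generator and its relations}

We recall Broaddus's theorem \cite[Theorem 4.2]{Broaddus}. Mark a point of $\Sigma$, and let $\alpha_1,\dots,\alpha_{2g}$ be a filling system of loops based there, whose chord diagram is a chain. This means that the ends of $\alpha_i$ and $\alpha_j$ alternate around the marked point exactly when $|i-j|=1$. The boundary of the simplex spanned by the $\alpha_i$ is a sphere in the complex of non-filling arc systems. Harer \cite{Harer} gives a homotopy equivalence from that complex to $\calC$. It sends an arc system to the essential boundary curves of a regular neighborhood and then forgets the marked point. The theorem says that the image of this sphere generates $\St$ as a $\Mod_g$-module.

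\begin{prop}\label{prop:generator}
The class of $z(w_0)$ generates the Steinberg module of $\Sigma_{w_0}$. It is fixed by the deck involution.
\end{prop}

\begin{proof}
Each $Y_S$ is invariant under the involution, which gives the second claim.

Write a regular neighborhood of $\bigcup_{j\in S}\alpha_j$ as a disc around the marked point with bands attached, and call it $N_S$. Closing up the core of each band by a straight chord of the disc gives a chain of curves $c_1,\dots,c_{2g}$. The preimages of the gaps in $\Sigma_{w_0}$ also form a chain of $2g$ curves. So we may identify $\Sigma$ with $\Sigma_{w_0}$ in such a way that $Y_S$, apart from disc components, is a regular neighborhood of $\bigcup_{j\in S}c_j$ \cite[\S1.3]{FM}.

Discard the disc components. For $S\subseteq S'$ we then have $Y_S\subset N_{S'}$. For $S$ nonempty and proper, both $Y_S$ and $N_S$ have essential boundary curves, since their homology has image of rank $|S|$ in $H$. Hence the nested sequences
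\[
Y_{S_1}\subset\dots\subset Y_{S_i}\subset N_{S_i}\subset\dots\subset N_{S_{2g-1}}
\]
define simplices of $\calC$. They form the usual prism homotopy between $z(w_0)$ and the barycentric subdivision of Broaddus's sphere, up to sign.
\end{proof}

Let $\Phi\colon\St\to H^{\otimes r}$ be equivariant. It then defines a map $\St(\Sigma')\to H^1(\Sigma')^{\otimes r}$ for every closed oriented surface $\Sigma'$ of genus $g$. Put
\[
\varphi=\Phi[z(w_0)]\in H^1(\Sigma_{w_0})^{\otimes r}.
\]

\begin{prop}\label{prop:relation}
There are classes $\psi(w')\in H^1(\Sigma_{w'})^{\otimes r}$, indexed by the words $w'$ with exactly one $3$-cycle, such that for every simple word $w$,
\begin{equation}\label{eq:relation}
\sum_{j\text{ removable}}(-1)^j\kappa_j^*\psi(w/j)=
\begin{cases}-\kappa^*\varphi&\text{if $w$ is special,}\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{prop}

\begin{proof}
A \emph{marking} of $w$ is a homotopy class of orientation-preserving homeomorphisms $\Sigma_w\to\Sigma$. Let $P$ be the vector space with basis the marked words, a word of length $m$ having degree $m-3$. It is a free $\Q[\Mod_g]$-module in each degree.

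Define $d$ on $P$ by the right side of \eqref{eq:boundary}, with $z$ erased and markings transported by $\kappa_j$ and $\kappa$. Then $d^2=0$. Indeed, $w/j$ is never special, and its removable gaps are those of $w$ not equal or adjacent to $j$. Collapses of two such gaps commute and occur with opposite signs. By Lemma~\ref{lem:boundary}, $z$ is an equivariant chain map from $P$ to the augmented singular chain complex $C_*$ of $\calC$.

Consider the quotient complex
\[
T=\bigl(C_{2g-2}/\partial C_{2g-1}\to C_{2g-3}\to\dots\to C_{-1}\bigr).
\]
The inclusion of $\St$, placed in degree $2g-2$, into $T$ is a quasi-isomorphism. Since $P$ is bounded and free, $z\colon P\to T$ is equivariantly homotopic to a chain map $\psi_0\colon P\to\St$. Thus $\psi_0d=0$. Also $\psi_0(x)=[z(x)]$ for every cycle $x$ of degree $2g-2$, because $T$ vanishes in degree $2g-1$.

Define $\psi(w')$ by evaluating $\Phi\psi_0$ on a marking of $w'$ and pulling back along that marking. By equivariance the marking does not matter. The identity $\Phi\psi_0d=0$ on a simple word is \eqref{eq:relation}.
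\end{proof}

\section{Points on graphs and the vanishing theorem}\label{sec:algebra}

Keep $\Phi$ and $\varphi$ as above. By Proposition~\ref{prop:generator}, $\Phi=0$ if $\varphi=0$. The deck involution fixes $\varphi$ and acts on $H^1(\Sigma_{w_0})$ by $-1$. So $\Phi=0$ if $r$ is odd. In this section we assume that $r$ is even.

\subsection{An algebra of words}

Let $G_w\subset\Sigma_w$ be the preimage of $\R\cup\{\infty\}$. It is a graph whose complement is a union of discs, so $H^1(\Sigma_w)$ injects into $H^1(G_w)$. For $0\le j\le m$, let $(j,i)$ be the edge that lies over the interval following the $j$th branch point and borders the lower half-plane of sheet $i$. Here $j=0$ refers to the interval before the first branch point. Orient all edges from left to right. Then $H^1(G_w)$ is spanned by the cochains $(j,i)$, subject to
\begin{equation}\label{eq:vertex}
\sum_{i\in O}(j-1,i)=\sum_{i\in O}(j,i)\qquad\text{for each $j$ and each orbit $O$ of $\pi_j$.}
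\end{equation}

Let $\calA$ be the $\Q$-algebra with generators $\sigma_\tau$, for the transpositions $\tau\in S_3$, and $x_i^\alpha$, for $1\le i\le3$ and $1\le\alpha\le r$. We call the $x_i^\alpha$ \emph{marks}. The relations are:
\begin{enumerate}
\item[(A1)] $\sum_{\tau\tau'=\pi}\sigma_\tau\sigma_{\tau'}=0$ for each of the two $3$-cycles $\pi$;
\item[(A2)] $\sigma_\tau$ commutes with $\sum_{i\in O}x_i^\alpha$ for each orbit $O$ of $\tau$;
\item[(A3)] all marks commute with each other.
\end{enumerate}
For a simple word $w$, define a linear map $H^1(G_w)^{\otimes r}\to\calA$ as follows. Send $\bigotimes_\alpha(j_\alpha,i_\alpha)$ to the product $\sigma_{\pi_1}\cdots\sigma_{\pi_m}$ with the mark $x_{i_\alpha}^\alpha$ inserted after the first $j_\alpha$ factors, for every $\alpha$. This is well defined by \eqref{eq:vertex}, (A2) and (A3).

\begin{exmp}
The monomial $\sigma_{\pi_1}\,x_3^2\,\sigma_{\pi_2}\sigma_{\pi_3}\,x_1^1\,\sigma_{\pi_4}\cdots\sigma_{\pi_m}$ records that point $2$ lies on the edge $(1,3)$ and point $1$ on the edge $(3,1)$. Such monomials play the role of the cell labels of \cite{BCGY} for the top cells of $\Conf_r(G_w)^+$. Relation (A2) is the coboundary of a cell in which a vertex is occupied. Relation (A3) lets points on the same edge pass one another.
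\end{exmp}

We now write $\varphi$ in this language. By \eqref{eq:vertex}, a class in $H^1(G_{w_0})$ has a unique representative
\[
\sum_{j=0}^{2g+1}\lambda_j\,(j,1)+\lambda\,\bigl((0,1)+(0,2)\bigr).
\]
If it comes from $\Sigma_{w_0}$, it vanishes on the boundaries of the two lower half-planes. This gives $\lambda=0$ and $\sum_j\lambda_j=0$.

By the insertion rule above, $\varphi$ therefore becomes an element $\varphi(\sigma;x)$ of the free product $\Q[\sigma]*\Q[x^1,\dots,x^r]$. It has degree $2g+1$ in $\sigma$ and degree one in each $x^\alpha$, and it is nonzero if $\varphi$ is. Because $\sum_j\lambda_j=0$, its value does not change if we add to each $x^\alpha$ an element that commutes with $\sigma$, with all the $x^\beta$, and with the other added elements. For $\tau=(ik)$ we apply this to multiples of $x_i^\alpha+x_k^\alpha$. As $r$ is even, we may define
\begin{equation}\label{eq:phitau}
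\varphi_\tau=\varphi(\sigma_\tau;x_i)=\varphi(\sigma_\tau;x_k)=\varphi\bigl(\sigma_\tau;\tfrac12(x_i-x_k)\bigr)\in\calA .
\end{equation}
Put $f=\sigma\varphi+\varphi\sigma$, which has degree $2g+2$ in $\sigma$, and put $f_\tau=\sigma_\tau\varphi_\tau+\varphi_\tau\sigma_\tau$. We abbreviate
\[
s=\sigma_{(12)},\qquad a=\sigma_{(13)},\qquad b=\sigma_{(23)},\qquad Z=a^2+b^2 .
\]
Then (A1) reads
\begin{equation}\label{eq:A1}
sa=-bs-ab,\qquad sb=-as-ba .
\end{equation}

\begin{lem}\label{lem:equation}
In $\calA$ we have
\begin{equation}\label{eq:commutator}
[f_{(12)},Z]+[s^2,f_{(13)}+f_{(23)}]=0 .
\end{equation}
\end{lem}

\begin{proof}
Restrict \eqref{eq:relation} to $G_w$, map it to $\calA$, and sum over all simple words $w$.

Fix a word $w'$ whose only $3$-cycle $\pi$ is in position $j$, and represent $\psi(w')$ on $G_{w'}$ by a combination of tensors of edges. There are three words $w$ with $w/j=w'$, one for each factorization $\pi=\tau\tau'$. Pulling back by $\kappa_j$ puts no mark over the collapsed gap. So a tensor of edges contributes $(-1)^j\sum_{\tau\tau'=\pi}u\,\sigma_\tau\sigma_{\tau'}\,u'$, with $u$ and $u'$ independent of the factorization. This is zero by (A1). Hence the left sides of \eqref{eq:relation} sum to zero.

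For the special words $(\tau,\dots,\tau,\tau')$ and $(\tau',\tau,\dots,\tau)$, the class $\kappa^*\varphi$ maps to $\varphi_\tau\sigma_{\tau'}$ and $\sigma_{\tau'}\varphi_\tau$ respectively. The algebra $\calA$ is graded by $S_3$, with $\sigma_\tau$ in degree $\tau$ and the marks in degree $1$. Separating degrees, we obtain
\[
\sum_{\tau\tau'=\pi}\bigl(\varphi_\tau\sigma_{\tau'}+\sigma_\tau\varphi_{\tau'}\bigr)=0
\]
for each $3$-cycle $\pi$. That is, the elements $\sigma_\tau+\epsilon\varphi_\tau$ of $\calA[\epsilon]/(\epsilon^2)$ satisfy (A1).

Relations \eqref{eq:A1} give $sa^2=b^2s+bab-aba$ and $sb^2=a^2s+aba-bab$. So (A1) implies $[s^2,a^2+b^2]=0$. Apply this to the elements $\sigma_\tau+\epsilon\varphi_\tau$ and take the coefficient of $\epsilon$.
\end{proof}

\subsection{A module for the algebra}

Let $M=\Q\langle a,b\rangle*\Q[y^1,\dots,y^r]$. Let $u\mapsto\bar u$ be the algebra involution of $M$ with $\bar a=-b$, $\bar b=-a$ and $\bar y^\alpha=y^\alpha$. Define a twisted derivation $D$ by
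\[
D(uv)=D(u)v+\bar u\,D(v),\qquad Da=-ab,\quad Db=-ba,\quad Dy^\alpha=0 .
\]
Define ordinary derivations $X_1^\alpha$ and $X_2^\alpha$, vanishing on every $y^\beta$, by
\[
X_1^\alpha a=[a,y^\alpha],\quad X_1^\alpha b=0,\qquad X_2^\alpha a=0,\quad X_2^\alpha b=[b,y^\alpha].
\]

\begin{lem}\label{lem:module}
The space $M$ is an $\calA$-module, on which $a,b,x_3^\alpha$ act by left multiplication by $a,b,y^\alpha$, and $s,x_1^\alpha,x_2^\alpha$ act by $D,X_1^\alpha,X_2^\alpha$. The operator $D^2$ is an ordinary derivation. It kills each $y^\alpha$, and $D^2u=[u,Z]$ for $u\in\Q\langle a,b\rangle$.
\end{lem}

\begin{proof}
Relations \eqref{eq:A1} are the twisted Leibniz rule for $D(au)$ and $D(bu)$. For $a$ and $b$, relation (A2) is the Leibniz rule for $X_1^\alpha$ and $X_2^\alpha$.

The operator $D$ commutes with left and right multiplication by $y^\alpha$, and $X_1^\alpha+X_2^\alpha$ is the inner derivation $u\mapsto[u,y^\alpha]$. This gives (A2) for $s$. The derivations $X_i^\alpha$ kill the $y^\beta$, and they commute on generators because the $y^\alpha$ commute. This gives (A3).

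One checks on generators that $\overline{Du}=-D\bar u$. Hence $D^2$ is an ordinary derivation. Finally $D^2a=-D(ab)=ab^2-b^2a=[a,Z]$, and likewise $D^2b=[b,Z]$.
\end{proof}

Put $\xi^\alpha=\frac12(X_1^\alpha-X_2^\alpha)$. The operators $D$ and $\xi^\alpha$ kill $1\in M$. Applying \eqref{eq:commutator} to $1$ and using \eqref{eq:phitau}, we obtain
\begin{equation}\label{eq:key}
f(D;\xi)(Z)=-D^2\bigl(f(a;y)+f(b;y)\bigr).
\end{equation}

\subsection{Counting odd runs}

Change variables to $p=a+b$ and $q=a-b$. Then $\bar p=-p$, $\bar q=q$ and $Z=\frac12(p^2+q^2)$. The operators become
\[
Dp=\tfrac12(q^2-p^2),\qquad Dq=\tfrac12[p,q],\qquad
\xi^\alpha p=\tfrac12[q,y^\alpha],\qquad \xi^\alpha q=\tfrac12[p,y^\alpha].
\]
The monomials in $p$, $q$ and the $y^\alpha$, up to reordering adjacent $y$'s, form a basis of $M$. For such a monomial $\omega$, let $\nu(\omega)$ be the number of maximal runs of consecutive $q$'s that have odd length.

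\begin{lem}\label{lem:runs}
Every monomial of $D\omega$ has $\nu\le\nu(\omega)$. Every monomial of $\xi^\alpha\omega$ has $\nu\le\nu(\omega)+1$.
\end{lem}

\begin{proof}
Apply $D$ to each letter $p$ and to each maximal run $q^k$. Since $\bar q=q$, we have $D(q^k)=\frac12[p,q^k]$, which changes no run. Replacing $p$ by $p^2$ changes no run either. Replacing $p$ by $q^2$ merges runs of lengths $k,l\ge0$ into one of length $k+l+2$, which does not increase $\nu$.

Apply $\xi^\alpha$ to each letter. Replacing $p$ by $qy^\alpha$ or $y^\alpha q$ lengthens one run, possibly empty, by one. Replacing $q$ by $py^\alpha$ or $y^\alpha p$ turns a run of length $k$ into two runs of total length $k-1$. In either case $\nu$ increases by at most one.
\end{proof}

\begin{prop}\label{prop:vanishing}
If $\Phi\colon\St\to H^{\otimes r}$ is equivariant and nonzero, then $r$ is even and $r\ge g$.
\end{prop}

\begin{proof}
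We have seen that $r$ is even and $\varphi\ne0$. Each term of $f(D;\xi)$ contains exactly $r$ operators $\xi^\alpha$, and the monomials of $Z$ have $\nu=0$. By Lemma~\ref{lem:runs}, all monomials on the left side of \eqref{eq:key} have $\nu\le r$. We will find one on the right side with $\nu=2\lceil g/2\rceil$.

The \emph{head} of a monomial is the part before its first mark, or the whole monomial if there is no mark. Let $\ell$ be the greatest length of a head in $f$. Then $f\ne0$ and $\ell\ge1$. Indeed, for $r>0$ a monomial of $\varphi$ with longest head gives a monomial of $\sigma\varphi$ that does not occur in $\varphi\sigma$, and for $r=0$ we have $f=2\sigma\varphi$. Choose a monomial of $f$ with head of length $\ell$, and let $c\ne0$ be its coefficient.

Put $F=f(a;y)+f(b;y)$, and substitute $a=\frac12(p+q)$ and $b=\frac12(p-q)$. Thus $F$ arises from $2^{-2g-1}f(\sigma;y)$ by replacing the $2g+2$ letters $\sigma$ by $p$'s and $q$'s, in all ways that use an even number of $q$'s.

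Choose $Q\subseteq\{2,4,\dots,2g+2\}$ with $|Q|=2\lceil g/2\rceil$. If $\ell\ge2$, require that $Q$ contain whichever of $\ell-1$ and $\ell$ is even. In our chosen monomial, replace the $k$th letter $\sigma$ by $q$ if $k\in Q$ and by $p$ otherwise, and write $y$ for $x$. The resulting monomial $\omega'$ begins with $p$ and has coefficient $2^{-2g-1}c$ in $F$. Set $\omega=q^2\omega'$, so that $\nu(\omega)=|Q|$.

By Lemma~\ref{lem:module}, $D^2$ acts on a monomial by replacing, in turn, each maximal subword $u$ in $p$ and $q$ by $uZ-Zu$. The head of $\omega$ has length $\ell+2$, and all heads in $F$ have length at most $\ell$. So $\omega$ can only arise when $u$ is the head. It cannot arise from $uZ$, because the last two letters of the head of $\omega$ are different. It arises from $-Zu$ exactly once, from the monomial $\omega'$.

Hence $\omega$ has coefficient $-2^{-2g-2}c\ne0$ in $D^2F$. By \eqref{eq:key}, $r\ge\nu(\omega)=2\lceil g/2\rceil$.
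\end{proof}

\section{From the theta graph to nonzero classes}\label{sec:theta}

In this section we write $\St_g$ for the Steinberg module in genus $g$, and we allow $g=1$. The curve complex of a torus is taken to be the discrete set of its essential curves, and $\St_1$ is its reduced $H_0$.

\subsection{An associahedral sphere}

Present $\Sigma$ as a double cover of the sphere, branched over $2g+2$ points on a circle. The arcs between consecutive branch points lift to curves $c_i$, indexed by $i\in\Z/(2g+2)$. We also write $c_i$ for their homology classes. With suitable orientations, the $c_i$ span $H$ subject to just two relations: those with $i$ even sum to zero, and so do those with $i$ odd.

A \emph{diagonal} is a partition of the branch points into two cyclic intervals, each with at least two points. It is realized by a curve that meets the circle twice. The sets of pairwise noncrossing diagonals form a simplicial sphere $K_g$ of dimension $2g-2$, the boundary of the dual associahedron.

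Sending each diagonal to a component of its preimage gives a simplicial map $K_g\to\calC$. Different choices of components give contiguous maps. So we obtain a class $\zeta_g\in\St_g$, well defined up to sign. A diagonal gives a separating curve exactly when its two intervals have odd size.

\begin{exmp}\label{ex:one}
For $g=1$, sending a curve $c$ to $c\otimes c$ defines an equivariant map $\Phi_1\colon\St_1\to H^{\otimes2}$. We have $\Phi_1(\zeta_1)=\pm(c_1\otimes c_1-c_2\otimes c_2)$.
\end{exmp}

\begin{exmp}\label{ex:two}
For $g=2$, three disjoint nonseparating curves $\alpha,\beta,\gamma$ in distinct isotopy classes form a pants decomposition dual to the theta graph. Orient them so that $\alpha+\beta+\gamma=0$ in $H$. Then $\alpha\wedge\beta$ is alternating in the three curves, and it does not change if all orientations are reversed. Assign this value to the oriented triangle $(\alpha,\beta,\gamma)$ of $\calC$, and assign zero to triangles containing a separating curve. As $\calC$ has dimension two, we obtain an equivariant map $\Phi_2\colon\St_2\to\Lambda^2H\subset H^{\otimes 2}$.

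Exactly two triangles of $K_2$ give no separating curve, namely $(c_1,c_3,c_5)$ and $(c_2,c_4,c_0)$. Hence $\Phi_2(\zeta_2)=\pm c_1\wedge c_3\pm c_2\wedge c_4$.
\end{exmp}

\subsection{Cutting along separating curves}

Let $0<h<g$. Let $Y\subset\Sigma$ be a subsurface of genus $h$ with one boundary curve $\delta$, and let $Y'$ be its complement. Write $\widehat Y$ and $\widehat Y'$ for the capped surfaces. The link of $\delta$ in $\calC$ is the join $\calC(Y)*\calC(Y')$, which maps to $\calC(\widehat Y)*\calC(\widehat Y')$.

Define a map on oriented simplicial chains by sending $[\delta,\gamma_1,\dots,\gamma_k]$ to $[\gamma_1,\dots,\gamma_k]$, and sending simplices that omit $\delta$ to zero. It anticommutes with the boundary. With the K\"unneth formula for joins, it gives
\[
\Res_Y\colon\St_g\longrightarrow\St(\widehat Y)\otimes\St(\widehat Y').
\]
For a given class, only finitely many isotopy classes of $Y$ have nonzero residue.

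Now let $\Phi'$ and $\Phi''$ be equivariant maps in genus $h$ and $g-h$, with values in tensor powers of degrees $r'$ and $r''$. Using $H=H_1(Y)\oplus H_1(Y')$, define an equivariant map
\[
\Phi'\star\Phi''=\sum_Y(\Phi'\otimes\Phi'')\circ\Res_Y\colon\St_g\longrightarrow H^{\otimes(r'+r'')} .
\]

\begin{lem}\label{lem:product}
Let $Y_i$ be a regular neighborhood of $c_i\cup\dots\cup c_{i+2h-1}$. Then
\[
(\Phi'\star\Phi'')(\zeta_g)=\sum_{i\in\Z/(2g+2)}\pm\,\Phi'(\zeta_h)_{Y_i}\otimes\Phi''(\zeta_{g-h})_{Y_i'},
\]
where the subscripts indicate the subsurface in which each factor is computed.
\end{lem}

\begin{proof}
Two distinct noncrossing diagonals with odd intervals lift to nonisotopic curves. So a simplex of $K_g$ has at most one vertex mapping to a given separating curve. The residue of $\zeta_g$ at that curve is therefore the sum of the images of the links of these vertices.

A diagonal together with an interval of $2h+1$ branch points gives one of the $Y_i$. The link of that diagonal is $K_h*K_{g-h}$. After capping, $\widehat Y_i$ and $\widehat Y_i'$ are double covers with $2h+2$ and $2(g-h)+2$ branch points, and the two factors map to their associahedral spheres.
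\end{proof}

\begin{prop}\label{prop:nonvanishing}
For every $g\ge1$ there is an equivariant map $\Phi_g\colon\St_g\to H^{\otimes2\lceil g/2\rceil}$ with $\Phi_g(\zeta_g)\ne0$.
\end{prop}

\begin{proof}
Examples~\ref{ex:one} and~\ref{ex:two} treat $g\le2$. For $g\ge3$, let $h=1$ if $g$ is odd and $h=2$ if $g$ is even, and set $\Phi_g=\Phi_h\star\Phi_{g-h}$. It has $2+(g-h)=2\lceil g/2\rceil$ tensor factors.

Put $e_i=c_i\otimes c_i$ if $h=1$, and $e_i=c_i\wedge c_{i+2}$ if $h=2$. We claim that the $2g+2$ tensors $e_i$ are linearly independent. The even and odd $c_i$ span complementary subspaces, so we may treat one parity at a time. We then have vectors $v_k$, for $k\in\Z/(g+1)$, whose only relation is $\sum v_k=0$.

Their squares are independent, since in the basis $v_1,\dots,v_g$ only $v_0\otimes v_0$ has cross terms. If $h=2$, then $g\ge4$. Let $v_k^*-v_l^*$ denote the functional with values $1$ on $v_k$, $-1$ on $v_l$, and $0$ on the other vectors. Then $(v_k^*-v_{k+3}^*)\wedge(v_{k+1}^*-v_{k+3}^*)$ is nonzero on $v_l\wedge v_{l+1}$ only for $l=k$. This proves the claim.

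By Lemma~\ref{lem:product} and the two examples,
\[
\Phi_g(\zeta_g)=\sum_i(\pm e_i\pm e_{i+1})\otimes t_i,\qquad t_i\in H_1(Y_i')^{\otimes(g-h)},
\]
and each $t_i$ is nonzero by induction. If this sum vanished, the claim would give $t_i=\pm t_{i-1}$ for all $i$. Then $t_0$ would lie in a tensor power of $\bigcap_iH_1(Y_i')$. That intersection is orthogonal to every $c_i$, so it is zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $H$ is self-dual, \eqref{eq:duality} reduces the theorem to deciding when there is a nonzero equivariant map $\St\to H^{\otimes r}$. By Proposition~\ref{prop:vanishing}, this forces $r$ to be even and at least $g$. Conversely, Proposition~\ref{prop:nonvanishing} gives such a map for $r=2\lceil g/2\rceil$. Tensoring with copies of the symplectic form gives one for every larger even $r$.
\end{proof}

\begin{rmk}
The mapping class groups of a surface with one marked point, or with one boundary component, have the same dualizing module $\St$ \cite{Harer}. So Theorem~\ref{thm:main} holds for them as well, in degrees $4g-3$ and $4g-2$ respectively.
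\end{rmk}

\begin{rmk}\label{rmk:open}
The maps $\Phi_g$ do not directly give classes on $\calM_{g,n}$. That would require a map from $\St$ to $H^{n-1}_c(\Conf_n(\Sigma))$ itself, and a map to one of its composition factors need not lift. The difference is visible in genus $3$. There Theorem~\ref{thm:main} gives a class with $r=4$, while the first top weight class in the virtual cohomological dimension of $\calM_{3,n}$ has $n=8$ \cite[Table 1]{BCGY2}. We do not determine the least $n$ for which $H^{4g-4+n}(\calM_{g,n};\Q)$ is nonzero.
\end{rmk}

\end{document}
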